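\documentclass[10pt,a4paper]{article}
\usepackage[a4paper]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{assumption}{Assumption}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\veps}{\varepsilon}
\newcommand{\mb}{\mathbf}
\newcommand{\mc}{\mathcal}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\supp}{supp}
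\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\osc}{osc}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\title{Bulk Universality Throughout the Delocalized Phase\\ of Sparse Random Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider random matrices with a bounded average number of non-zero entries per row. The main examples are Erd\H{o}s--R\'enyi graphs of constant mean degree and the Anderson model on random regular graphs. Their Dyson equation is an equation for a probability distribution. We show that on the real axis, outside a countable set, it has at most one non-real solution. From this we deduce a local law on all scales above the eigenvalue spacing. We then prove that the local eigenvalue statistics converge to those of the GOE, in measure with respect to the energy. For both examples this holds on the entire absolutely continuous spectrum of the limiting tree, with no assumption that the degree is large or the disorder weak. In particular, the absolutely continuous spectrum contains no non-ergodic extended phase.
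\end{abstract}

\section{Introduction}

The resolvent of a large random matrix is usually governed by a self-consistent equation, the Dyson equation. For a Wigner matrix it reads $-m^{-1}=z+m$ and leads to the semicircle law. Its stability close to the real axis yields a local law, that is, control of the resolvent almost down to the scale $N^{-1}$ of the eigenvalue spacing. The local law in turn is the main input for Wigner--Dyson--Mehta universality, which asserts that the eigenvalues on the scale $N^{-1}$ are distributed like those of a Gaussian ensemble. See \cite{EY} for an account.

This programme has been carried out for more and more structured Dyson equations. For non-commutative polynomials in Wigner matrices, Erd\H{o}s, Kr\"uger and Nemish \cite{EKN} proved the bulk local law under a stability hypothesis. Fronk, Kr\"uger and Nemish \cite{FKN} treated the edges of quadratic polynomials by reducing the matrix equation to a scalar one with a non-linear self-energy. Recently Guionnet, Huang and Wang \cite{GHW} obtained bulk universality for non-composite polynomials. In all these models the resolvent entries concentrate, the unknown of the Dyson equation is deterministic, and the work lies in inverting a stability operator.

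The picture changes when a Wigner matrix is diluted until each row has only $O(1)$ non-zero entries. The diagonal resolvent entries then stay random in the limit, and the Dyson equation becomes the distributional identity of Abou-Chacra, Anderson and Thouless \cite{AAT},
\begin{equation}
-\frac1\Gamma\overset{d}{=}z-v+\sum_{j=1}^k\Gamma_j .
\label{DE}
\end{equation}
Here $k$ is a random number of neighbours, $v$ is a random diagonal entry, and the $\Gamma_j$ are independent copies of $\Gamma$. The solution is the Green function of a random tree. Such matrices can have localized as well as delocalized eigenvectors. Absolutely continuous spectrum on the regular tree was established by Klein \cite{Klein} at weak disorder and by Aizenman and Warzel \cite{AW} far outside the perturbative regime. Aggarwal and Lopatto \cite{AL} located the mobility edge at large degree. For Poisson Galton--Watson trees of large mean degree, absolutely continuous spectrum was found by Arras and Bordenave \cite{AB}.

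Mirlin and Fyodorov \cite{MF} predicted Wigner--Dyson statistics for the finite matrices in the whole delocalized phase. For the Anderson model on random regular graphs this was later disputed. An intermediate phase was proposed, with extended eigenvectors that live on $o(N)$ sites \cite{BRT,DAKS}, while \cite{TMS} argued that it is a finite size effect.

On the mathematical side, bulk universality was proved in \cite{HLY} for Erd\H{o}s--R\'enyi graphs whose degree grows like a power of $N$. For random regular graphs of fixed degree without potential, edge universality is due to Huang, McKenzie and Yau \cite{HMY}, and bulk universality was obtained in \cite{HHW,OA1}. The preprint \cite{OA2} allows a sufficiently weak uniform potential, at fixed energies inside the unperturbed band. Beyond weak disorder, quantum ergodicity \cite{AS} and the mobility edge \cite{LL} have been transferred from the tree to finite graphs. We are not aware of a proof of Wigner--Dyson statistics beyond weak disorder, or for Erd\H{o}s--R\'enyi graphs of any constant mean degree.

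Here we prove the prediction of \cite{MF} at every degree and disorder strength, in measure with respect to the energy (Theorem~\ref{thm main} and Corollary~\ref{cor models}). No stability operator is inverted. The proof rests on three observations. First, at a real energy \eqref{DE} has at most one solution that is not concentrated on $\R$. Together with a compactness argument this gives the local law for all $\Im z\gg N^{-1}$. Second, rare local patterns of the disorder act as reflecting boundary conditions with an arbitrary prescribed phase. With them we build bounded subgraphs whose insertion leaves the law of the matrix asymptotically unchanged, but which act on the eigenvalues like a small GOE matrix. Third, convexity of spherical integrals shows that a GOE component of any variance much larger than $N^{-1}$ enforces the microscopic loop equations. By a theorem of Bourgade and Huang \cite{BH}, these characterize the $\mathrm{Sine}_1$ process.

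Several tools are borrowed. The hyperbolic distance was applied to \eqref{DE} in \cite{FHS}. Resampling the neighbours of a vertex by switchings goes back to \cite{BKY}. The passage from weak to strong convergence of boundary values is in the spirit of \cite{ASW}, and the tail estimates in the appendix are in the spirit of \cite{AW2}. Moment bounds were derived from loop equations in \cite{BMP}. Comparison with a Gaussian divisible matrix is part of the strategy described in \cite{EY}.

\subsection*{Notations}

We write $\HH$ for the open upper half-plane, $\overline\HH=\HH\cup\R$, and $z=E+\I\eta$. Large matrices are boldfaced. The relation $X\lesssim Y$ means $X\le CY$ with $C$ independent of $N$. Throughout, $B\subset\R$ is a bounded Borel set. Random functions of the energy converge \emph{in measure on $B$} if they do so with respect to $\Leb|_B\otimes\Pb$. Lebesgue null sets of energies are discarded without comment.

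A \emph{Herglotz function} is an analytic map $f:\HH\to\overline\HH$, extended by $f(\bar z)=\overline{f(z)}$. Its boundary value is $f(E):=f(E+\I0)$. The Schwarz--Pick lemma gives $\eta|f'(z)|\le\Im f(z)$. Hence a bound at one point implies locally uniform bounds, and $f(E+\I\eta)$ is Lipschitz in $\log\eta$ for the spherical metric, with a universal constant. For any real self-adjoint operator with resolvent $\mb G$ we use the Ward identity and the classical weak type bound for Stieltjes transforms,
\begin{equation}
\sum_y|G_{xy}(z)|^2=\frac{\Im G_{xx}(z)}\eta,\qquad
\Leb\Big\{E:\ \sup_{\eta>0}|G_{xy}(E+\I\eta)|>\lambda\Big\}\le\frac C\lambda .
\label{basic}
\end{equation}
By $\mb W$ we denote an unnormalized GOE matrix, $\E W_{xy}^2=1+\delta_{xy}$, independent of everything else. The bulk limit of the GOE with intensity $1/\pi$ is denoted by $\mathrm{Sine}_1$.

\section{Main results}

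\begin{assumption}
Let $p$ be a probability distribution on $\{0,1,2,\dots\}$ with $p_d>0$ for some $d\ge3$. Let $\nu$ be a probability measure on $\R$ with $\int|v|^{\veps_0}\nu(\dd v)<\infty$ for some $\veps_0>0$. We consider
\begin{equation}
\mb H=\mb A+\diag(v_1,\dots,v_N)
\end{equation}
under the following conditions.
\begin{enumerate}
\item $\mb A$ is the adjacency matrix of a uniform simple graph with prescribed degrees $d_1,\dots,d_N$. Their empirical distribution converges to $p$, and $\sum_xd_x^2\lesssim N$.
\item The $v_x$ are i.i.d.\ with law $\nu$ and independent of $\mb A$.
\item There is disorder: $\nu$ is not a point mass, or $p$ charges two different degrees $d,d'\ge2$.
\end{enumerate}
\end{assumption}

Let $\wh p_k$ be the probability distribution proportional to $(k+1)p_{k+1}$. Let $\mathsf T$ be the Galton--Watson tree with offspring law $\wh p$, and let $\mathsf T^\circ$ be its variant in which the root has offspring law $p$. Both carry i.i.d.\ potentials with law $\nu$. The neighbourhoods of finitely many independent uniform vertices of the graph converge in total variation to those of independent copies of $\mathsf T^\circ$. Likewise, the two sides of a uniform edge converge to independent copies of $\mathsf T$ \cite{vdH}. The corresponding operators on the trees are almost surely essentially self-adjoint \cite{AlLy}, so resolvent entries converge at each fixed $z\in\HH$.

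Let $\Gamma(z)$ and $G(z)$ be the root entries of the resolvents on $\mathsf T$ and $\mathsf T^\circ$. The function $m(z):=\E G(z)$ is the Stieltjes transform of the limiting eigenvalue distribution, and $\rho(E):=\pi^{-1}\Im m(E)$ is the density of its absolutely continuous part.

A \emph{solution} of \eqref{DE} at $z\in\overline\HH$ is a law on $\overline\HH\setminus\{0\}$ for which \eqref{DE} holds with independent $k\sim\wh p$, $v\sim\nu$ and $\Gamma_j$. We call it \emph{non-real} if it charges $\HH$. The law $\mu_z$ of $\Gamma(z)$ is a solution for $z\in\HH$. By Fubini's theorem, so is the law $\mu_E$ of $\Gamma(E)$ for almost every $E\in\R$.

\begin{definition}[Delocalized phase]
We set
\begin{equation}
\mc A:=\{E\in\R:\ \mu_E\text{ is non-real}\},\qquad
\mc D:=\{E\in\mc A:\ \E\Im G(E)=\Im m(E)\}.
\end{equation}
\end{definition}

Thus $\mc A$ is the essential support of the absolutely continuous spectrum of the tree. On $\mc D$ this spectrum accounts for the whole density of states. Let $\lambda_\alpha$ and $\psi_\alpha$ be the eigenvalues and real orthonormal eigenvectors of $\mb H$.

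\begin{theorem}[Bulk universality]\label{thm main}
Let $B\subset\mc D$, and let $\Phi$ be a bounded function of point configurations that is continuous in the vague topology. Then
\begin{equation}
\lim_{N\to\infty}\int_B\Big|\E\,\Phi\Big(\sum_\alpha\delta_{N\pi\rho(E)(\lambda_\alpha-E)}\Big)-\E\,\Phi(\mathrm{Sine}_1)\Big|\,\dd E=0 .
\label{eq main}
\end{equation}
\end{theorem}

In general $\mc D$ can be smaller than $\mc A$. For instance, isolated vertices with a continuous potential contribute localized states. In the cases of interest the two sets coincide.

\begin{prop}[Purity of the spectrum]\label{prop pure}
If $p_0=p_1=p_2=0$, or if $\nu$ is purely atomic, then $\mc D=\mc A$ up to a null set.
\end{prop}

The proof is given in Appendix~\ref{app pure}. An Erd\H{o}s--R\'enyi graph conditioned on its degrees is uniform, and its degrees satisfy our assumption with Poisson $p$, in probability. We therefore obtain the following.

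\begin{corollary}\label{cor models}
The convergence \eqref{eq main} holds for every bounded Borel set $B\subset\mc A$ in each of the following models.
\begin{enumerate}
\item The Anderson model on the random $d$-regular graph, for every $d\ge3$ and every non-degenerate potential distribution with a finite moment of some positive order.
\item The adjacency matrix of the Erd\H{o}s--R\'enyi graph $G(N,d/N)$, for every fixed $d>1$.
\end{enumerate}
\end{corollary}

\begin{remark}
The first case includes uniform, Gaussian, Cauchy and Bernoulli potentials. We do not determine the set $\mc A$, for which we refer to \cite{Klein,AW,AL}. In the second case, by \cite{AB}, the proportion of $[-2\sqrt d,2\sqrt d]$ covered by $\mc A$ tends to one as $d\to\infty$.
\end{remark}

\begin{remark}
The absolute value in \eqref{eq main} is inside the integral. The statement is thus stronger than universality after averaging in energy, but weaker than universality at every fixed energy. The latter is false for Erd\H{o}s--R\'enyi graphs, since finite components produce a dense set of atoms. We obtain no rate of convergence.
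\end{remark}

Theorem~\ref{thm main} is assembled from four intermediate results. The first takes the place of the usual stability analysis.

\begin{theorem}[Uniqueness on the real axis]\label{thm unique}
For all $E\in\R$ outside a countable set, \eqref{DE} has at most one non-real solution at $z=E$.
\end{theorem}

\begin{theorem}[Local law]\label{thm LL}
Let $\eta_N\to0$ with $N\eta_N\to\infty$, and let $\mb G=(\mb H-E-\I\eta_N)^{-1}$. In measure on any $B\subset\mc A$, the empirical distribution of $(G_{xx})_{x\le N}$ converges weakly to the law of $G(E)$. In measure on any $B\subset\mc D$, we also have $N^{-1}\Tr\mb G\to m(E)$.
\end{theorem}

\begin{corollary}[Eigenvector delocalization]\label{cor deloc}
For every fixed $K$ and every sequence $M_N\to\infty$,
\begin{equation}
\Omega(E,K):=\sum_{\alpha:\,|\lambda_\alpha-E|\le K/N}\ \sum_x\psi_\alpha(x)^2\,\mb 1\big(N\psi_\alpha(x)^2>M_N\big)\longrightarrow0
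\end{equation}
in measure on any $B\subset\mc D$. In particular, these eigenvectors have asymptotically no mass on any set of $o(N)$ vertices.
\end{corollary}

To a symmetric matrix $\mb M$ of size $(1+o(1))N$ we associate the microscopic Stieltjes transform
\begin{equation}
s_E^{\mb M}(w):=\Tr\big(N(\mb M-E)-w\big)^{-1}.
\end{equation}
It is an element of the space $\mc N$ of Herglotz functions together with the constant $\infty$. This space is compact and metrizable for locally uniform convergence in the spherical metric. A \emph{test function} is a smooth compactly supported function of finitely many values $s(w_1),\dots,s(w_l)$. Test functions and constants span a dense subspace of $C(\mc N)$. For two sequences of random matrices we write $\mb M\simeq\mb M'$ on $B$ if
\begin{equation}
\int_B\big|\E F(s_E^{\mb M})-\E F(s_E^{\mb M'})\big|\,\dd E\to0\qquad\text{for all test functions }F .
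\end{equation}
Equivalently, the Prokhorov distance between the two laws on $\mc N$ tends to zero in $L^1(B)$.

\begin{prop}[Gaussian component]\label{prop Gauss}
Suppose that there are no isolated vertices, and let $B\subset\mc D$. There are $t_N\to\infty$ with $t_N\le N$ and random symmetric matrices $\mb H^0$, not depending on $E$, such that $\mb H\simeq\mb H^0+\sqrt{t_N}\,\mb W/N$ on $B$.
\end{prop}

\begin{prop}[Gaussian divisible matrices]\label{prop div}
Let $\mb M=\mb H^0+\sqrt{t_N}\,\mb W/N$, where $\mb H^0$ is any random real symmetric matrix of size $(1+o(1))N$, and $t_N\to\infty$ with $t_N\le N$. Suppose that for a measurable function $m:B\to\HH$
\begin{equation}
\lim_{K\to\infty}\limsup_{N\to\infty}\int_B\E\min\big\{1,|s_E^{\mb M}(\I K)-m(E)|\big\}\,\dd E=0 .
\label{weak LL}
\end{equation}
Then \eqref{eq main} holds for the eigenvalues of $\mb M$, with $\pi\rho=\Im m$.
\end{prop}

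\begin{proof}[Proof of Theorem~\ref{thm main}]
We first remove the isolated vertices. If $p_0=0$ there are $o(N)$ of them, and for most $E$ none has its potential within $O(1/N)$ of $E$. If $p_0>0$, split $m$ according to whether the root is isolated and apply Fatou's lemma to both parts. For almost every $E\in\mc D$ this shows that $\nu$ has derivative zero at $E$, and that $E$ lies in the set $\mc D$ of the model without isolated vertices. So these vertices play no role in either case.

By Theorem~\ref{thm LL}, the matrix $\mb H$ satisfies \eqref{weak LL}. Hence so does the Gaussian divisible matrix of Proposition~\ref{prop Gauss}, and Proposition~\ref{prop div} applies to it. The point configuration is a continuous function of $s\in\mc N\setminus\{\infty\}$, and by \eqref{weak LL} no mass escapes to $\infty$. Therefore \eqref{eq main} transfers back to $\mb H$.
\end{proof}

\section{Properties of the Dyson equation}\label{sec DE}

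In this section we prove Theorem~\ref{thm unique} and the following lemma. The lemma is the only place where the presence of disorder is used.

\begin{lemma}[Reflecting boundary conditions]\label{lemma support}
For almost every $E\in\mc A$, the support of $\mu_E$ contains $\R$.
\end{lemma}

We begin with some terminology. If $\mathsf T$ is almost surely finite, then every solution at a real energy is real. So assume that $\mathsf T$ is supercritical. Write $\mathsf T_x$ for the subtree rooted at $x$. Call $x$ \emph{infinite} if $\mathsf T_x$ is infinite, and \emph{branching} if it has at least two infinite children. Starting at an infinite vertex $x$ and following infinite children, we reach a first branching vertex $w=w(x)$ after a geometrically distributed number of edges, possibly zero. A \emph{step} is a pair $(x,y)$ in which $y$ is an infinite child of $w(x)$. Given that $x$ is infinite, the expected number $\kappa$ of steps from $x$ is finite.

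Let $\mc E$ be the set of energies that are, with positive probability, an eigenvalue of the operator restricted to some finite connected subset of $\mathsf T$. This set is countable. Suppose that $z\in\overline\HH\setminus\mc E$ and that numbers $\Gamma_x\in\overline\HH$ satisfy
\begin{equation}
\Gamma_x=\Big(v_x-z-\sum_{y\text{ child of }x}\Gamma_y\Big)^{-1}
\label{rec}
\end{equation}
at every vertex. For infinite $x$ let $R$ be the resolvent of the finite tree $\mathsf T_x\setminus\mathsf T_w$, and let $w^-$ be the parent of $w$. The Schur complement formula gives
\begin{equation}
\Gamma_x=a_x+\frac{b_x^2}{c_x-\zeta_x},\qquad \zeta_x:=\sum_{y\text{ child of }w(x)}\Gamma_y ,
\label{step}
\end{equation}
with $a_x=R_{xx}$, $b_x=R_{xw^-}\ne0$ and $c_x=v_w-z-R_{w^-w^-}$. If $w=x$, then $a_x=0$, $b_x=1$ and $c_x=v_x-z$. Since $\Im c_x\le0$,
\begin{equation}
|\Gamma_x|\le|a_x|+\frac{|b_x|^2}{\Im\zeta_x}.
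\label{step bound}
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm unique}]
Let $E\notin\mc E$, and let $\mu,\wt\mu$ be non-real solutions.

\emph{Step 1: coupling.} Applying the recursion to both coordinates with the same $(k,v)$ defines a map from the set of couplings of $\mu$ and $\wt\mu$ to itself. This set is convex and weakly compact. The map is continuous, because the denominators vanish with probability zero. By the Schauder--Tychonoff theorem it has a fixed point. Kolmogorov's extension theorem then provides labels $(\Gamma_x,\wt\Gamma_x)$ on $\mathsf T$, with marginals $\mu$ and $\wt\mu$, that both satisfy \eqref{rec}. The labelled subtrees of the children of any vertex are independent copies of the labelled tree.

If $\mathsf T_x$ is finite, then $\Gamma_x=\wt\Gamma_x\in\R$. We have $\Im\Gamma_x=|\Gamma_x|^2\sum_y\Im\Gamma_y$. So $\mu(\R)<1$ is a fixed point of the generating function of $\wh p$, and therefore equals the extinction probability. It follows that almost surely both labels of every infinite vertex lie in $\HH$. Define
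\begin{equation}
\xi_x:=\frac{\Gamma_x-\wt\Gamma_x}{(\Im\Gamma_x\Im\wt\Gamma_x)^{1/2}}
\end{equation}
for infinite $x$, and $\xi_x:=0$ otherwise. From $\Gamma_x-\wt\Gamma_x=\Gamma_x\wt\Gamma_x\sum_y(\Gamma_y-\wt\Gamma_y)$ we get, for infinite $x$,
\begin{equation}
\xi_x=\omega_x\sum_{y\text{ child of }x}q_y\,\xi_y,\qquad
\omega_x:=\frac{\Gamma_x\wt\Gamma_x}{|\Gamma_x\wt\Gamma_x|},\qquad
q_y:=|\Gamma_x\wt\Gamma_x|\Big(\frac{\Im\Gamma_y\Im\wt\Gamma_y}{\Im\Gamma_x\Im\wt\Gamma_x}\Big)^{1/2}.
\label{xi rec}
\end{equation}
The Cauchy--Schwarz inequality gives $\sum_yq_y\le1$. Moreover $\omega_x\ne1$, since a product of two points of $\HH$ is never positive.

\emph{Step 2: $\xi$ is bounded.} For a step $(x,y)$ let $\sigma=\zeta_x-\Gamma_y$ and $\wt\sigma=\wt\zeta_x-\wt\Gamma_y$. Both lie in $\HH$, because $w(x)$ has another infinite child. Call the step \emph{tame} if
\[
|a_x|,\ |b_x|,\ |\sigma|,\ |\wt\sigma|,\ (\Im\sigma)^{-1},\ (\Im\wt\sigma)^{-1}\le M .
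\]
The expected number $\kappa_M$ of steps from an infinite vertex that are not tame tends to zero as $M\to\infty$. Fix $M$ with $2\kappa\kappa_M<1$. Tameness of $(x,y)$ does not depend on the labelled tree $\mathsf T_y$. Hence the expected number of sequences of $2n$ successive steps from the root that contain no two consecutive tame steps is at most $(2\kappa\kappa_M)^n$. Almost surely, therefore, every infinite ray contains two consecutive tame steps.

Let $(x,y)$ and $(y,y')$ be tame. Then \eqref{step bound} gives $|\Gamma_y|,|\wt\Gamma_y|\le M+M^3$, and so
\[
|\xi_{w(x)}|=\frac{|\zeta_x-\wt\zeta_x|}{(\Im\zeta_x\Im\wt\zeta_x)^{1/2}}\le 2M(2M+M^3).
\]
If the root is infinite, then by \eqref{xi rec} there is an infinite ray from the root along which $|\xi|$ is non-decreasing. So the same bound holds at the root, almost surely.

\emph{Step 3: $\xi$ vanishes.} Omit the index of the root and number its children $1,\dots,k$. Give the index $0$ to a further independent copy of the labelled tree. Set
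\[
T:=\frac{(\Im\Gamma\Im\wt\Gamma\Im\Gamma_0\Im\wt\Gamma_0)^{1/2}}{|1-\Gamma\Gamma_0|\,|1-\wt\Gamma\wt\Gamma_0|},
\qquad\text{so that}\qquad
Tq_j=\frac{(\Im\Gamma_j\Im\wt\Gamma_j\Im\Gamma_0\Im\wt\Gamma_0)^{1/2}}{\big|v-E-\sum_{i=0}^k\Gamma_i\big|\,\big|v-E-\sum_{i=0}^k\wt\Gamma_i\big|}.
\]
Both fractions are read as zero when the numerator vanishes. We have $T\le1/4$, because $|1-gg'|^2\ge4\Im g\Im g'$ for $g,g'\in\HH$. The weight $Tq_j$ is symmetric under exchanging the trees $0$ and $j$. The weight $T$ is symmetric under exchanging the tree $0$ with the whole original tree. Thus
\begin{equation}
\E\,T|\xi|\le\E\sum_{j=1}^kTq_j|\xi_j|=\E\sum_{j=1}^kTq_j|\xi_0|\le\E\,T|\xi_0|=\E\,T|\xi| .
\end{equation}
By Step~2 all terms are finite, so equality holds in the triangle inequality. This means that the non-zero numbers among $\xi_1,\dots,\xi_k$ almost surely have the same argument. They are independent, and $\Pb(k\ge2)>0$. Hence $\arg\xi$ is a deterministic constant on $\{\xi\ne0\}$. On this event \eqref{xi rec} forces $\omega=1$, which is impossible. So $\xi=0$ and $\mu=\wt\mu$.
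\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemma support}]
Let $S=\HH\cap\supp\mu_E$. For $k\ge1$ with $\wh p_k>0$ and $v\in\supp\nu$, the hyperbolic isometry $f_{k,v}(g)=(v-E-kg)^{-1}$ maps $S$ into itself.

Suppose that $S$ is bounded in the hyperbolic metric. Then it is compact, so each $f_{k,v}$ maps it onto itself and fixes its circumcentre $g\in\HH$. But the equation $kg^2-(v-E)g+1=0$ with non-real $g$ determines the real pair $(k,v)$, and by assumption there are at least two such pairs. Hence $S$ is unbounded.

If $k$ is the largest element of $\supp\wh p$, the spectrum of the tree lies within distance $2\sqrt k$ of $\supp\nu$. So, whether or not $\supp\wh p$ is bounded, for almost every $E\in\mc A$ there are $k\in\supp\wh p$ and $v$ in a fixed countable dense subset of $\supp\nu$ with $|v-E|<2\sqrt k$. Then $f_{k,v}$ is a hyperbolic rotation. For all but countably many $E$ its angle is an irrational multiple of $\pi$. Therefore $S$ is a union of concentric circles with unbounded radii, and these accumulate at every real point.
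\end{proof}

\section{Proof of the local law}

We work in the configuration model, that is, with a uniform matching of the half-edges. Since $\sum d_x^2\lesssim N$, it is simple with probability bounded away from zero \cite{Janson}. Convergence in measure therefore transfers to the simple graph.

For a half-edge $h$, let $\bar h$ be its partner. As a matrix index, $h$ stands for its vertex. Let $\Gamma_h(z)$ be the $(h,h)$ entry of the resolvent after the edge $\{h,\bar h\}$ has been deleted, and let $\mu_{N,z}$ be the empirical distribution of the $\Gamma_h(z)$. Fix a real Lipschitz function $f$ on the Riemann sphere and an integer $k$, and set
\begin{equation}
\mc R_k(z):=\int f\Big(\frac1{v-z-g_1-\dots-g_k}\Big)\,\nu(\dd v)\prod_{j=1}^k\mu_{N,z}(\dd g_j).
\end{equation}

\begin{lemma}[Approximate Dyson equation]\label{lemma approx}
Let $\mc S_k(z)$ be the average of $f(\Gamma_h(z))$ over the half-edges at vertices of degree $k+1$, where $p_{k+1}>0$. For every $K_N\to\infty$ and every $B$,
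\[
\sup_{K_N/N\le\eta\le1}|\mc S_k(E+\I\eta)-\mc R_k(E+\I\eta)|\to0\qquad\text{in measure on }B .
\]
The same holds if $\mc S_k(z)$ is the average of $f(G_{xx}(z))$ over the vertices of degree $k$, where $p_k>0$.
\end{lemma}

The lemma is proved at the end of the section.

\begin{proof}[Proof of Theorem~\ref{thm LL}]
Let $Q_N(E)$ be the average of $\sup_\eta|\Gamma_h(E+\I\eta)|^{1/2}$ over $h$. By \eqref{basic} we have $\int_BQ_N\,\dd E\lesssim1$. It thus suffices to prove convergence on $\{Q_N\le M\}$ for each fixed $M$, along a suitable subsequence of any given subsequence. We choose it so that two properties hold for almost every energy and realization. First, the convergence in Lemma~\ref{lemma approx}, with $K_N=N\eta_N$, holds for all $k$ and a countable dense set of functions $f$. Second, $\mu_{N,z}\to\mu_z$ for all $z\in\HH$. Fix such a realization and such an energy $E\in\mc A\setminus\mc E$, and keep only those $N$ with $Q_N(E)\le M$.

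Choose $\eta_N'\ge\eta_N$ tending to zero so slowly that $\mu_{N,E+\I\eta_N'}\to\mu_E$. The measures $\mu_{N,E+\I\eta}$ with $\eta\in[\eta_N,\eta_N']$ are tight. By Lemma~\ref{lemma approx}, each of their limit points $\mu$ as $N\to\infty$ solves \eqref{DE} at $E$. Put $J(\mu)=\int\min\{1,\Im g\}\,\mu(\dd g)$. By Theorem~\ref{thm unique}, either $J(\mu)=0$ or $\mu=\mu_E$. In particular, no limit point has $J(\mu)=J(\mu_E)/2$.

The function $\eta\mapsto J(\mu_{N,E+\I\eta})$ is continuous, and its value at $\eta'_N$ tends to $J(\mu_E)>0$. By the intermediate value theorem, no limit point has $J(\mu)=0$. Hence $\mu_{N,E+\I\eta_N}\to\mu_E$. The second part of Lemma~\ref{lemma approx} now gives the first claim.

On $\mc D$, the first claim and Fatou's lemma yield $N^{-1}\Im\Tr\mb G\ge\Im m(E)-o(1)$ in measure. The second claim follows from Lemma~\ref{lemma boundary}(2).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor deloc}]
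Choose $K_N\to\infty$ with $K_N=o(M_N)$ and $K_N=o(N)$, and let $\mb G$ be the resolvent at $E+\I K_N/N$. If $|\lambda_\alpha-E|\le2K_N/N$, then $\psi_\alpha$ contributes at least $N\psi_\alpha(x)^2/(5K_N)$ to $\Im G_{xx}$. Therefore
\[
\frac{\Omega(E,2K_N)}{K_N}\le\frac5N\sum_x\Im G_{xx}\,\mb 1\Big(\Im G_{xx}>\frac{M_N}{5K_N}\Big).
\]
By Theorem~\ref{thm LL}, the empirical distribution of $\Im G_{xx}$ converges on $\mc D$, and its mean converges to the mean of the limit. So the right-hand side tends to zero in measure.

Now divide $\R$ into intervals of length $K_N/N$. If such an interval contains a point $E$ with $\Omega(E,2K_N)\le\veps K_N$, then the average of $\Omega(\cdot,K)$ over that interval is at most $2K\veps$. The claim follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemma approx}]
Fix $\eta$, and write $K=N\eta\ge1$ and $Y=\mc S_k-\mc R_k$. We show that for some $c>0$
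\begin{equation}
\int_B\E\,Y^2\,\dd E\lesssim K^{-c}.
\label{Y bound}
\end{equation}
This bound is integrable against $\dd\eta/\eta$, and $Y$ is Lipschitz in $\log\eta$. So it implies the lemma.

Call a quantity $X$ \emph{negligible}, written $X\approx0$, if $\{|X|>K^{-c}\}$ has measure $O(K^{-c})$ for some $c>0$. By \eqref{basic} and the moment condition on $\nu$, a negligible quantity stays negligible when it is multiplied by a potential or by an entry of any resolvent. Here matrices and indices may be random but must not depend on $E$. We use two facts.
\begin{enumerate}
\item[(a)] Let $x$ be a uniform half-edge, independent of $\mb H$ and of a vertex $u$. Then $G_{ux}\approx0$ and $G_{u\bar x}\approx0$. Indeed, $\sum d_y^2\lesssim N$, the Ward identity and $\int\Im G_{uu}\,\dd E=\pi$ give $\int_B\E|G_{ux}|\,\dd E\lesssim K^{-1/2}$.
\item[(b)] Let $U,U'$ be vertex sets of bounded size with $\mb G_{UU'}\approx0$. Add or delete edges within $U'$, or resample potentials there. By the resolvent identity, $\mb G_{UU'}$ stays negligible and $\mb G_{UU}$ changes by a negligible amount.
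\end{enumerate}

Let $h$ be a uniform half-edge at a vertex $o$ of degree $k+1$, and let $h_1,\dots,h_k$ be the other half-edges at $o$. For $j=1,\dots,k$ choose an independent uniform half-edge $x_j\ne h_j$, match $h_j$ to $x_j$, and match their former partners to each other. Resample the potential at $o$ as well. Denote the resulting objects by a prime. Then $(\mb H',h)$ has the same law as $(\mb H,h)$, so
\begin{equation}
\E\,Y^2=\E\,Y\big(f(\Gamma_h)-\mc R_k\big)=\E\,Y'\big(f(\Gamma'_h)-\mc R'_k\big).
\label{switch}
\end{equation}
At a cost of $O(1/N)$ we may assume that $o$ carries no loop and that the $x_j$ belong to distinct edges not incident to $o$. For a further independent uniform half-edge $x$, facts (a) and (b) give $\Gamma'_x\approx\Gamma_x$. Hence $Y'\approx Y$ and $\mc R_k'\approx\mc R_k$.

Let $\mb G^c$ be the resolvent of $\mb H$ after deleting the edges at $o$ and the edges $\{x_j,\bar x_j\}$. By (a) and (b), we have $G^c_{x_jx_j}\approx\Gamma_{x_j}$ and $G^c_{x_1\bar h_1}\approx0$. Given the remaining graph, the $3k$ half-edges $x_j,\bar x_j,\bar h_j$ are exchangeable. So the entry of $\mb G^c$ between any two of them is negligible, including the entry between $x_j$ and $\bar x_j$. By (b), inserting the edges $\{\bar x_j,\bar h_j\}$ has a negligible effect on the entries between $x_1,\dots,x_k$. The Schur complement formula at $o$ now gives
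\[
\frac1{\Gamma'_h}\approx v_o'-z-\sum_{j=1}^k\Gamma_{x_j}.
\]
After these replacements, the last bracket in \eqref{switch} has conditional mean $O(1/N)$ given $\mb H$. This proves \eqref{Y bound}. For $G_{xx}$ we switch all half-edges at $o$ and argue in the same way.
\end{proof}

\section{Creating a Gaussian component}

In this section we prove Proposition~\ref{prop Gauss}. Fix $d_*\ge3$ with $p_{d_*}>0$. Let $\mb H^{(j)}$ be the model obtained by deleting $j$ entries equal to $d_*$ from the degree sequence, where $j$ is even. For a given $k$, let $\ell_1,\ell_2,\dots$ be independent copies of
\begin{equation}
\ell=\frac1{\sqrt k}\sum_{i=1}^k\pm\,e_{x_i},
\label{ell}
\end{equation}
with independent uniform vertices $x_i$ and independent uniform signs. Let $g_1,g_2,\dots$ be independent standard Gaussian vectors. The proposition is a consequence of three lemmata.

\begin{lemma}[Simulating a finite rank perturbation]\label{lemma sim}
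Fix $k$ and non-zero real numbers $c_1,\dots,c_{2n}$ with $c_{2a-1}=c_{2a}$. There is a $j$ such that $\mb H\simeq\mb H^{(j)}+\sum_ac_a\ell_a\ell_a^t$ on every $B\subset\mc A$.
\end{lemma}

\begin{lemma}[Gaussian vectors]\label{lemma CLT}
Fix $c_1,\dots,c_{2n}$ and let $k=k_N\to\infty$. Then, on every $B\subset\mc D$,
\[
\mb H+\sum_ac_a\ell_a\ell_a^t\ \simeq\ \mb H+\frac1N\sum_ac_ag_ag_a^t .
\]
\end{lemma}

\begin{lemma}[Gaussian matrices]\label{lemma Lind}
Let $\mb Z=g_1g_1^t+g_2g_2^t-g_3g_3^t-g_4g_4^t$. Regard a test function $F$ as a function of a symmetric matrix $\mb L$, through $s(w)=\Tr(\mb L-w)^{-1}$. Then, uniformly in $\mb L$, in its dimension and in $\theta\in(0,1]$,
\[
|\E F(\mb L+\theta\mb Z)-\E F(\mb L+2\theta\mb W)|\le C_F\theta^3 .
\]
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop Gauss}]
Fix $t$ and $n\ge t$, and let $\theta=\sqrt{t/(4n)}$. Take $2n$ coefficients equal to $\theta$ and $2n$ equal to $-\theta$. Lemma~\ref{lemma sim} remains true if $k=k_N\to\infty$ slowly enough, with some $j_N=o(N)$. The matrices $\mb H^0=\mb H^{(j_N)}$ satisfy our assumption, so Lemma~\ref{lemma CLT} applies to them. Scaling by $N$ in place of $N-j_N$ makes no difference in the limit. Thus
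\[
\mb H\simeq\mb H^0+\frac\theta N(\mb Z_1+\dots+\mb Z_n)
\]
with independent copies $\mb Z_i$ of $\mb Z$. By Lemma~\ref{lemma Lind}, replacing the $\mb Z_i$ one at a time turns the perturbation into $\sqrt t\,\mb W/N$, at a total cost of $C_Fn\theta^3\le C_Ft^{3/2}n^{-1/2}$. A diagonal argument, first in $n$ and then in $t$, completes the proof.
\end{proof}

\subsection{Proof of Lemma~\ref{lemma sim}}

We first show that planting a bounded forest cannot be detected. Let $\mathsf F$ be a forest on $j$ vertices, with free half-edges added so that all degrees equal $d_*$. Suppose that the free half-edges are grouped into $r$ ordered pairs. Let $\chi_1,\dots,\chi_r\ge0$ be bounded measurable functions of the $R$-neighbourhood of an oriented edge, each with positive mean on the limiting tree. Let $I$ be an interval with $\nu(I)>0$.

In the graph of $\mb H^{(j)}$, choose independent oriented edges $\mathsf e_1,\dots,\mathsf e_r$ with probabilities proportional to $\chi_1,\dots,\chi_r$. Cut $\mathsf e_a$ and attach its two halves to the $a$-th pair of free half-edges. Give the new vertices independent potentials with law $\nu(\,\cdot\,|I)$.

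\begin{lemma}[Planting]\label{lemma plant}
Up to relabelling of the vertices, the total variation distance between the resulting matrix and $\mb H$ tends to zero.
\end{lemma}

\begin{proof}
Let $\Sigma$ be the event that the $(2R+2)$-neighbourhoods of the $\mathsf e_a$ are disjoint trees with degrees at most $L$, and that each normalizing sum $\sum_{\mathsf e}\chi_a(\mathsf e)$ is within a factor $1+o(1)$ of its deterministic asymptotic value. By local convergence, $\Pb(\Sigma)\to1$ as $N\to\infty$ and then $L\to\infty$.

Choose the labels of the new vertices uniformly among those of degree $d_*$. The construction can be undone once the position of $\mathsf F$ and of its free half-edges is known. Hence the law of the outcome, restricted to $\Sigma$, has a density with respect to the law of $\mb H$ of the form $C_N(1+o(1))\sum\prod_a\chi_a(\mathsf e_a)$. The sum runs over the embedded copies of $\mathsf F$ with potentials in $I$ whose removal gives a configuration in $\Sigma$.

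Let $q$ be the number of components of $\mathsf F$. After division by $N^q$ the sum is bounded. Up to an error that vanishes in probability, it is then an average over $q$-tuples of vertices of a bounded function of their neighbourhoods. So for large $L$ it converges in probability to a positive constant. The density therefore differs from the constant $\Pb(\Sigma)$ by $o(1)$ in $L^1$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemma sim}]
\emph{Step 1: an idealized construction.} Fix $v_*\in\supp\nu$. We modify the matrix $\mb H^{(j)}-z$ by adding vertices of degree $d_*$ with diagonal entry $v_*-E$. For now we also allow \emph{caps}. A cap of value $b\in\R\setminus\{0\}$ is a leaf with diagonal entry $1/b$. Eliminating it subtracts $b$ from the diagonal entry of its neighbour. So a new vertex with at least one cap can be given any real effective diagonal entry.

Suppose that a vertex with effective diagonal entry zero has exactly two neighbours $u,u'$ that are not caps. It acts as a Lagrange multiplier for the constraint $\psi(u')=-\psi(u)$. Up to a sign, the determinant is unchanged if we delete it and merge $u'$ into $u$. In the merger the two diagonal entries are added and the other edges at $u'$ change sign.

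Now take a path $u_1,\dots,u_{2l+2}$ and subdivide each of its edges by such a multiplier. For $i\le l$, attach an outgoing edge to either $u_{2i}$ or $u_{2i+1}$. Fill all remaining half-edges with caps, which is possible because $d_*\ge3$. The path collapses to a single vertex with $l$ outgoing edges of prescribed signs. We give it any desired diagonal entry by tuning the caps at $u_1$, and set the effective entry of every other vertex that has a cap to zero. In this way we can realize any forest with edge weights $\pm1$ and real diagonal entries.

To create $c\,\ell\ell^t$, choose oriented edges $(x_i,y_i)$, $i\le k$. Replace each by a path $x_i,n_i,u_i,y_i$ with edge weights $1,1,-1$ and zero diagonal entries at $n_i$ and $u_i$. Then $n_i$ merges $u_i$ into $x_i$, which restores the edge $(x_i,y_i)$. Join all the $u_i$, with suitable signs, to one further vertex with diagonal entry $-k/c$. Eliminating that vertex adds $c\,\ell\ell^t$ to the matrix.

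We do this for each $c_a$. Let $\mathsf F$ be the forest of all new vertices other than caps. Its size $j$ depends only on $k$ and $n$. We give all caps at the same vertex the same value. Then each cap value is a non-constant affine function of $E$, so we may assume that it avoids $0$ and $\pm1$. The list of cap values does not depend on the signs in \eqref{ell}. As $c_{2a-1}=c_{2a}$, the caps can therefore be grouped into pairs of equal value. A pair with value $b$ arises by cutting an isolated edge with matrix
\[
D_b=\begin{pmatrix}1/b&1\\1&1/b\end{pmatrix}.
\]

\emph{Step 2: finding caps in the graph.} Fix $\veps>0$. On the two sides of an edge of the limiting tree, the boundary values $\Gamma(E)$ and $\Gamma'(E)$ are independent with law $\mu_E$. By Lemma~\ref{lemma support}, both lie within $\veps$ of $b$ with positive probability. Let $\chi$ be the conditional probability of this event given the $R$-neighbourhood of the edge. Under the law biased by $\chi$, the event has probability $\E\chi^2/\E\chi$, which tends to one as $R\to\infty$. On this event, the boundary value of the $2\times2$ block of the resolvent on the edge is $D_b^{-1}+O(\veps)$.

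We apply Lemma~\ref{lemma plant} to $\mathsf F$ with $I=(v_*-\veps,v_*+\veps)$. For each pair of caps we use the weight $\chi$ just defined. For the edges $(x_i,y_i)$ we use the weight $1/d_{x_i}$, so that the $x_i$ are independent uniform vertices. The construction depends on $E$. For almost every $E\in\mc A$, however, its outcome has asymptotically the law of $\mb H$.

Let $\mb G$ be the resolvent of $\mb H^{(j)}$ at $z=E+w/N$, with $w\in\HH$ fixed. We take the limits $N\to\infty$, $R\to\infty$, $\veps\to0$ in this order. Let $U$ be the set of endpoints of the edges chosen as caps, and let $U'$ be the set of all $x_i$ and $y_i$. We claim that, in measure,
\begin{equation}
\mb G_{UU}\to\bigoplus D_b^{-1},\qquad \mb G_{UU'}\to0 .
\label{caps}
\end{equation}
Let $\phi\in\R^U$ and $\beta=\langle\phi,\bigoplus D_b^{-1}\phi\rangle\in\R$. Couple unbiased random edges with independent limiting trees. Apply Lemma~\ref{lemma boundary}(1) to the function $\exp(\I\tau\langle\phi,\mb G\phi\rangle)$, $\tau>0$, and test against $e^{-\I\tau\beta}\mb 1_B\prod\chi/\E\chi$. Under the biased law this gives
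\[
\int_B\E\exp\big(\I\tau(\langle\phi,\mb G\phi\rangle-\beta)\big)\,\dd E\to\Leb(B).
\]
The integrand has modulus at most one, so it tends to one in measure. As $\tau$ and $\phi$ are arbitrary, the first part of \eqref{caps} follows. In particular $\Im G_{uu}\to0$ for $u\in U$. The vertices of $U'$ are independent of $U$ given the graph, and each of them equals a given vertex $y$ with probability $O(d_y/N)$. So the Ward identity gives the second part.

\emph{Step 3: conclusion.} Divide the characteristic polynomial of the planted matrix by that of $\mb H^{(j)}$. The ratio is a fixed polynomial in the entries of $\mb G$ on $U\cup U'$ and in the numbers $v_u-z$, $u\in\mathsf F$. The entries on $U'$ are tight by \eqref{basic}. By \eqref{caps}, the ratio differs by $o(1)$ in measure from its value in the idealized construction. By Step~1, that value is a non-zero constant, independent of $N$ and $w$, times
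\begin{equation}
\det\big(1+C\,\Xi(w)\big),\qquad C=\diag(c_a),\quad \Xi_{ab}(w)=\langle\ell_a,\mb G\ell_b\rangle .
\label{det}
\end{equation}
The reciprocal of \eqref{det} is tight. Indeed, it equals $\det(1-C\,\Xi')$, where $\Xi'$ is formed with the resolvent of the perturbed matrix. All these analytic functions of $w$ are locally bounded in measure. So the approximation is locally uniform and extends to logarithmic derivatives. Since $s_E^{\mb M}(w)=-\partial_w\log\det(\mb M-E-w/N)$, the lemma follows.
\end{proof}

\subsection{Proofs of Lemmata~\ref{lemma CLT} and \ref{lemma Lind}}

\begin{proof}[Proof of Lemma~\ref{lemma CLT}]
Define $\Xi$ as in \eqref{det} with the resolvent of $\mb H$, and define $\Xi^g$ with $g_a/\sqrt N$ in place of $\ell_a$. Write $s=s_E^{\mb H}$. As in Step~3 above, it suffices to show that the conditional laws of $\Xi$ and $\Xi^g$ given $(E,\mb H)$ are asymptotically equal, in measure.

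Let $x_\alpha=N(\lambda_\alpha-E)$. For fixed $K'$ the number of $\alpha$ with $|x_\alpha|\le K'$ is tight. The variables $\sqrt N\langle\ell_a,\psi_\alpha\rangle$ are centred, uncorrelated and of variance one. Each is a sum of $k$ independent terms, and Corollary~\ref{cor deloc} is Lindeberg's condition for them. So those with $|x_\alpha|\le K'$ are asymptotically independent standard Gaussians. In the spectral decomposition of $\Xi(w)-\Xi(w')$, the terms with $|x_\alpha|>K'$ have conditional expected norm $O(\Im s(\I K')/K')$. The same is true for $\Xi^g$. Hence, for each fixed $K$, the pairs
\begin{equation}
\big(\Xi(\cdot)-\Re\Xi(\I K),\ \Im\Xi(\I K)\big)\quad\text{and}\quad\big(\Xi^g(\cdot)-\Re\Xi^g(\I K),\ \Im\Xi^g(\I K)\big)
\label{pairs}
\end{equation}
have asymptotically the same conditional law. This remains true if $K=K_N\to\infty$ slowly.

It remains to compare the real parts. The matrix $\Xi^g(\I K_N)$ has conditional mean $s(\I K_N)$ times the identity, and its entries have variance $O(\Im s(\I K_N)/K_N)$. By Theorem~\ref{thm LL} it converges to $m(E)$. By \eqref{pairs}, $\Im\Xi(\I K_N)\to\Im m(E)$. At a fixed $z\in\HH$, the law of large numbers and the Ward identity give $\langle\ell_a,(\mb H-z)^{-1}\ell_b\rangle\to\delta_{ab}m(z)$. We apply Lemma~\ref{lemma boundary}(2) to the real quadratic forms of this matrix and obtain $\Xi(\I K_N)\to m(E)$ as well.
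\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemma Lind}]
Let $\mc GF=\frac12\E\,D^2F[\mb W,\mb W]$ be the generator of $\mb L\mapsto\mb L+\sqrt t\,\mb W$. We have $\E\,\mb W\mb X\mb W=\Tr\mb X+\mb X^t$. So $\mc GF$ and $\mc G^2F$ are finite sums of derivatives of $F$, multiplied by traces of non-empty products of resolvents. All these traces are bounded on the support of $F$. Hence $\E F(\mb L+2\theta\mb W)=F+4\theta^2\mc GF+O(\theta^4)$.

Adding $\theta\mb Z$ changes each $s(w_i)$ by a bounded amount, since $\mb Z$ has rank at most four. We may thus assume that $s(w_1)$ is bounded, for otherwise $F(\mb L+\theta\mb Z)$, $F(\mb L)$ and $\mc GF(\mb L)$ all vanish. Then the variables $\Xi_{ab}(w)=\langle g_a,(\mb L-w)^{-1}g_b\rangle$ and their derivatives have bounded moments of all orders. The change in $s$ equals $-\partial_w\log\det(1+\theta C\,\Xi)$ with $C=\diag(1,1,-1,-1)$. Outside an event of probability $O(\theta^{10})$ we have $\theta\Vert\Xi(w_i)\Vert\le1/2$ for all $i$, and Taylor expansion gives
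\[
\E F(\mb L+\theta\mb Z)=F+\theta\,\E\,DF[\mb Z]+\tfrac12\theta^2\,\E\,D^2F[\mb Z,\mb Z]+O(\theta^3).
\]
The matrix $\mb Z$ is centred and has the same covariance as $2\mb W$. This proves the claim.
\end{proof}

\section{Universality for Gaussian divisible matrices}

For a smooth function $F$ of $s(w_1),\dots,s(w_l)$, and for $\zeta\in\C\setminus\R$, define
\begin{equation}
\mc L_\zeta F:=\big(s(\zeta)^2+s'(\zeta)\big)F+2\sum_{i}\frac{\partial F}{\partial s(w_i)}\,\partial_{w_i}\frac{s(\zeta)-s(w_i)}{\zeta-w_i}.
\end{equation}
Here the list of points $w_i$ is taken to be closed under conjugation, and the derivatives of $F$ are Wirtinger derivatives. We use the case $\beta=1$ of the characterization theorem of Bourgade and Huang.

\begin{theorem}[{\cite[Theorem~1.5]{BH}}]\label{thm BH}
Let $s$ be a random Herglotz function whose representing measure is a locally finite sum of unit point masses, and let each $s(w)$ have finite moments of all orders. Suppose that $\E[\mc L_wF+F]=0$ for all $w\in\C\setminus\R$ and all monomials $F=s(w_1)\cdots s(w_l)$, with $l\ge0$ and $w_i\in\C\setminus\R$. Then the poles of $s$ form the $\mathrm{Sine}_1$ process.
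\end{theorem}

\begin{proof}[Proof of Proposition~\ref{prop div}]
\emph{Step 1: the external force is locally constant.} Write $t=t_N$ and condition on $\mb H^0$. Let $y_\alpha$ be the eigenvalues of $N\mb M=N\mb H^0+\sqrt t\,\mb W$. Their joint density is proportional to
\[
\prod_{\alpha<\beta}|y_\alpha-y_\beta|\,\exp\Big(-\frac{|y|^2}{4t}+\Psi(y)\Big),\qquad
\Psi(y)=\log\int\exp\Big(\frac N{2t}\Tr\mb O\diag(y)\mb O^t\mb H^0\Big)\dd\mb O,
\]
where $\dd\mb O$ is the Haar measure on the orthogonal group. Put $\wh y_\alpha=2t\,\partial_\alpha\Psi$ and $V_\alpha=(y_\alpha-\wh y_\alpha)/(2t)$. The function $\Psi$ is convex and symmetric, so the $\wh y_\alpha$ are ordered in the same way as the $y_\alpha$. Moreover, $\wh y_\alpha$ is the conditional mean, given $y$, of the quadratic form of $N\mb H^0$ on the $\alpha$-th eigenvector. Hence
\[
|y_\alpha-\wh y_\alpha|\le X:=\sqrt t\;\E\big[\Vert\mb W\Vert\,\big|\,y,\mb H^0\big],\qquad \E X\lesssim\sqrt{tN}\le N .
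\]
It follows that the total variation of $V_\alpha$ along the ordered eigenvalues in an interval $I$ is at most $(|I|+X)/t$.

Let $x_\alpha=y_\alpha-NE$, and let $\osc_r(E)$ be the largest value of $|V_\alpha-V_\beta|$ with $|x_\alpha|,|x_\beta|\le r$. A given eigenvalue satisfies $|x_\alpha|\le r$ for a set of energies of measure $2r/N$. So $\int_B\E\osc_r\dd E\lesssim r/t$ for $r\le N$. For $r>N$ the same bound follows from $\osc_r\le X/t$. Therefore
\begin{equation}
\int_B\Theta_N(E)\,\dd E\lesssim\frac1t,\qquad\text{where}\quad \Theta_N(E):=\E\sum_{r=1,2,4,\dots}r^{-2}\osc_r(E).
\label{osc}
\end{equation}

\emph{Step 2: eliminating the force.} Let $s=s_E^{\mb M}$. For a rational function $f(x)=\sum_\zeta f_\zeta/(x-\zeta)$ with non-real poles, write $s[f]=\sum f_\zeta s(\zeta)$ and $\mc L_f=\sum f_\zeta\mc L_\zeta$. Integration by parts along the vector field $(F\,f(x_\alpha))_\alpha$ gives
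\[
\E\,\mc L_fF=-2\,\E\Big[F\sum_\alpha f(x_\alpha)V_\alpha\Big].
\]
Let $F$ be a test function, and let $f,g$ be two such rational functions that are $O(|x|^{-4})$ at infinity. Then
\begin{equation}
\E\big[\mc L_f(F\,s[g])-\mc L_g(F\,s[f])\big]
=-2\,\E\Big[F\sum_{\alpha,\beta}f(x_\alpha)g(x_\beta)(V_\alpha-V_\beta)\Big]=O(\Theta_N(E)).
\label{two fields}
\end{equation}
For the last bound, note that $\sum_\alpha(1+x_\alpha^2)^{-1}=\Im s(\I)$ is bounded on the support of $F$. Hence the sum of $|f|+|g|$ over the points with $|x_\alpha|\ge r$ is $O((1+r)^{-2})$.

\emph{Step 3: passing to the limit.} Suppose that \eqref{eq main} fails. Then, along a subsequence, the integrand exceeds some $\delta>0$ on sets $B_N\subset B$ of measure at least $\delta$. We may assume that $m(B_N)$ lies in a fixed compact subset of $\HH$. Choose $K_i\to\infty$ so fast that the upper limit in \eqref{weak LL} is less than $4^{-i}\delta/10$ for $K=K_i$ and $K=2K_i$. By \eqref{osc} and Markov's inequality there are $E_N\in B_N$ such that $\Theta_N(E_N)\to0$ and, for each $i$ and all large $N$,
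\[
\E\min\big\{1,|s^{\mb M}_{E_N}(\I K)-m(E_N)|\big\}\le2^{-i},\qquad K\in\{K_i,2K_i\}.
\]
Along a further subsequence, $m(E_N)\to m_*=a+\I b\in\HH$, and $s^{\mb M}_{E_N}$ converges in law to a random Herglotz function $s$. Its representing measure is the vague limit of the point configurations. We have $s(\I K_i)\to m_*$ and $s(2\I K_i)\to m_*$ in probability. The integrand on the left of \eqref{two fields} is a bounded continuous function of $s$, so its expectation vanishes for the limit.

\emph{Step 4: the loop equations.} Fix $w\in\C\setminus\R$. For $K=K_i$ take
\[
g(x)=\frac{K^3}{(x^2+K^2)(x^2+4K^2)},\qquad f(x)=\frac{g(x)}{g(w)(x-w)} .
\]
The residues of $f$ and of $g$ stay bounded as $K\to\infty$ and sum to zero, and $f_w=1$. In \eqref{two fields} replace $F$ by $F\chi(s(\I K))$, where $\chi$ is smooth, compactly supported and equal to one near $m_*$. On its support, $s$ is bounded and $s'=O(1/K)$ at the far poles $\pm\I K,\pm2\I K$. Every difference quotient term in $\mc L$ that involves a far pole is $O(1/K)$ as well.

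At the far poles, $s(\zeta)^2-2as(\zeta)\to-|m_*|^2$ in probability. The terms $2as(\zeta)$ cancel between the two summands of \eqref{two fields}. Finally, $s[g]$ converges to the non-zero constant $\frac b\pi\int g$. Dominated convergence now yields
\[
\E\big[\mc L_wF+(|m_*|^2-2a\,s(w))F\big]=0 .
\]
Replace $s(w)$ by $(s(w/b)-a)/b$, which multiplies the poles by $b$. The identity becomes
\begin{equation}
\E[\mc L_wF+F]=0\qquad\text{for all test functions }F.
\label{loop}
\end{equation}

\emph{Step 5: moments.} In \eqref{loop} take $w=\I$ and $F=\bar u^2(1+|u|^2)^{(q-3)/2}\chi(u/M)$, where $u=s(\I)$ and $\chi\ge0$ is now a cutoff equal to one near zero. The derivatives and difference quotients of $s$ that occur are $O(|u|)$. Hence
\[
\E\,|u|^4(1+|u|^2)^{(q-3)/2}\chi(u/M)\le C_q\,\E(1+|u|)^q
\]
uniformly in $M\ge1$. By induction on $q=0,1,2,\dots$, all moments of $s(\I)$ are finite, and hence so are those of every $s(w)$. By dominated convergence, \eqref{loop} extends to monomials. Theorem~\ref{thm BH} identifies the limiting point process as $\mathrm{Sine}_1$. This contradicts $E_N\in B_N$.
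\end{proof}

\appendix
\section{Appendix}

\subsection{Boundary values of Herglotz functions}

\begin{lemma}\label{lemma boundary}
Let $f_N,f$ be random analytic functions on $\HH$ such that $f_N(z)\to f(z)$ in probability for each $z$. Let $\zeta_N\in\HH$ be deterministic, with $\zeta_N\to0$.
\begin{enumerate}
\item If $|f_N|\le1$, then $f_N(E+\zeta_N)\to f(E)$ in the weak-$*$ topology of $L^\infty(\Leb\otimes\Pb)$.
\item If the $f_N$ are Herglotz functions and $\Im f_N(E+\zeta_N)\ge\Im f(E)-o(1)$ in measure on $B$, then $f_N(E+\zeta_N)\to f(E)$ in measure on $B$.
\end{enumerate}
\end{lemma}

\begin{proof}
The Poisson integral of $E\mapsto f_N(E+\zeta_N)$ at $z$ is $f_N(z+\zeta_N)$, which converges to $f(z)$. Products of Poisson kernels with indicators of events span a dense subspace of $L^1$. This proves (1).

For (2), apply (1) to $e^{\I\tau f_N}$ with $\tau>0$. These functions converge weakly in $L^2(\Leb|_B\otimes\Pb)$. By hypothesis, the upper limit of their norms is at most the norm of the limit, so they converge strongly. As $\tau$ is arbitrary, the claim follows.
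\end{proof}

\subsection{Proof of Proposition~\ref{prop pure}}\label{app pure}

We use the notation of Section~\ref{sec DE}, with $\Gamma_x$ the Green function of $\mathsf T_x$ at $z=E+\I\eta$, $\eta\le1$. Let $\mc A_0$ be the set of $E\in\mc A\setminus\mc E$ at which the boundary values exist and are finite and non-zero almost surely, and at which $\E\sup_\eta|\Gamma(E+\I\eta)|^{1/2}<\infty$. If $\nu$ is atomic, we also remove the countably many eigenvalues of finite trees whose potentials are atoms of $\nu$. By \eqref{basic}, the set $\mc A\setminus\mc A_0$ is null. Fix $E\in\mc A_0$.

For infinite $x$ put $X_x=1/\Im\Gamma_x$ and $Z_x=1/\Im\zeta_x$. Let $P_x$ be the product of $|\Gamma_u|$ along the path from $x$ to $w(x)$, so that $P_x=|b_x|/|c_x-\zeta_x|$. Taking imaginary parts in \eqref{rec} gives
\begin{equation}
X_x\le P_x^{-2}Z_x,\qquad Z_x\le\min\{X_y:\ (x,y)\text{ is a step}\}.
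\label{XZ}
\end{equation}

\emph{Step 1: a polynomial tail.} Condition on $x$ being infinite. The number $P_x^{-1}$ is the modulus of a tridiagonal determinant. It is at most $\prod_u(2+|v_u-z-\sigma_u|)$, where $u$ runs along the path and $\sigma_u$ is the sum of $\Gamma$ over the children of $u$ off the path. Given the length of the path, the factors are independent, and they have a moment of some fixed positive order that is bounded uniformly in $\eta$. The length is geometric. Hence $\sup_\eta\E P_x^{-c}<\infty$ for some $c>0$.

Let $\Upsilon(\lambda)=\sup_\eta\Pb(X_x>\lambda)$. Since $\inf_\eta\Im\Gamma_x>0$ almost surely, $\Upsilon(\lambda)\to0$ as $\lambda\to\infty$. The minimum in \eqref{XZ} is over at least two independent variables, so
\[
\Upsilon(\lambda)\le\Upsilon(\lambda^{2/3})^2+C\lambda^{-c/6}.
\]
Choose $\lambda_0$ large, and then $\gamma>0$ so small that $\Upsilon(\lambda)\le\frac12\lambda^{-\gamma}$ on $[\lambda_0^{2/3},\lambda_0]$. By induction this bound holds for all $\lambda\ge\lambda_0$.

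\emph{Step 2: improving the exponent.} On the event that $\mathsf T^\circ$ is infinite, condition on the finite part $\mc F_n$ of it that lies outside the subtrees $\mathsf T_y$ reached from the root in $n$ steps. Constants may now depend on $\mc F_n$ and $E$, but not on $\eta$. Under either hypothesis of the proposition, and for every value of $\mc F_n$, the quantities $a_x,b_x,b_x^{-1},c_x$ and the Green functions of the finite subtrees within $\mc F_n$ are bounded. Indeed, in the first case every vertex is branching. In the second, $E$ is not an eigenvalue of any finite piece.

Thus $X_x\le C(1+|\zeta_x|^2)Z_x$. For a step $(x,y)$, \eqref{step} shows that $|\Gamma_y|\le C$ or $|\Gamma_y|\le CP_y$. In the latter case $|\Gamma_y|^2Z_x\le|\Gamma_y|^2X_y\le CZ_y$. Hence, if $x$ is at most $n-2$ steps from the root,
\begin{equation}
X_x\le C\Big(Z_x+\sum_{y:\,(x,y)\text{ a step}}Z_y\Big).
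\label{XZ2}
\end{equation}
At distance $n-1$, both $X$ and $Z$ have conditional polynomial tails with an exponent that does not depend on $n$ or $\mc F_n$. This follows from Step~1 and the moment bound on $\Gamma$. By \eqref{XZ}, independence and \eqref{XZ2}, the exponent doubles with every two steps towards the root. At the root, \eqref{step bound} gives $|G|\le C(1+Z)$. So there is an $n(E)$ such that
\begin{equation}
\sup_{\eta\le1}\E\big[|G(E+\I\eta)|^2\,\big|\,\mc F_n\big]<\infty
\label{L2}
\end{equation}
for all $n\ge n(E)$ and every value of $\mc F_n$.

\emph{Step 3: conclusion.} Let $\mc A_n=\{E\in\mc A_0:\ n(E)\le n\}$, where $n(E)$ is chosen measurably. Consider the conditional mean, given $\mc F_n$, of the spectral measure at the root. By \eqref{L2}, the imaginary part of its Stieltjes transform converges at every $E\in\mc A_n$ to the finite limit $\E[\Im G(E)\,|\,\mc F_n]$. By the theorem of de la Vall\'ee Poussin, its restriction to $\mc A_n$ is absolutely continuous, with density $\pi^{-1}\E[\Im G(E)\,|\,\mc F_n]$. Finite trees give no mass to $\mc A_0$. Taking expectations and letting $n\to\infty$, we find $\Im m(E)=\E\Im G(E)$ almost everywhere on $\mc A$. \qed

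\end{document}
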